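\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb Z_{\ge0}}
\newcommand{\A}{\mathbf A}
\newcommand{\K}{\mathbf K}
\newcommand{\OO}{\mathbf O}
\newcommand{\W}{\mathbf W}
\newcommand{\B}{\mathbf B}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\hT}{\widehat{\mathcal T}}
\newcommand{\tT}{\widetilde{\mathcal T}}
\newcommand{\U}{\mathcal U}
\newcommand{\hU}{\widehat{\mathcal U}}
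\newcommand{\V}{\mathcal V}
\newcommand{\LL}{\mathscr L}
\newcommand{\tB}{\widetilde B}
\newcommand{\Jex}{J_{\mathrm{ex}}}
\newcommand{\Jfr}{J_{\mathrm{fr}}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\lambda}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title{Upper global bases of arbitrary quantum cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every skew-symmetrizable quantum cluster algebra we construct a family of bar-invariant formal Laurent series which is independent of the seed, contains all quantum cluster monomials, and has the triangularity property of the upper global basis. It is a topological basis of a completion of the upper cluster algebra. Earlier constructions require a reddening sequence. Ours rests on a series of Donaldson--Thomas type, which we define for an arbitrary exchange matrix and whose behavior under mutation we determine. As an application, the product of any two quantum cluster monomials has the form conjectured by Leclerc for upper global bases.
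\end{abstract}

\maketitle

\section*{Introduction}

Our aim is to construct an analogue of the upper global basis for every skew-symmetrizable quantum cluster algebra, with no hypothesis on the exchange matrix, and to show that it contains all quantum cluster monomials. Like theta functions, the members of this basis are a priori formal Laurent series.

Fomin and Zelevinsky \cite{FZ02} expected cluster algebras to carry bases which resemble the upper global (dual canonical) basis of a quantum group and contain the cluster monomials. The quantum cluster algebras of Berenstein and Zelevinsky \cite{BZ05} are the natural setting for this problem, since a global basis is characterized by bar-invariance together with a congruence modulo $q$.

For the quantum unipotent coordinate algebras $A_q(\mathfrak n(w))$ of symmetric type, the expectation was confirmed by Kang, Kashiwara, Kim and Oh \cite{KKKO} by means of monoidal categorification. They also proved Leclerc's conjecture \cite{L03} in that case. It says in particular that, in the product of a real basis element with any basis element, the lowest power of $q$ occurs in exactly one term.

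Qin \cite{Q17} turned this multiplicative property into a definition, that of the \emph{common triangular basis}; for acyclic seeds see also \cite{BZ14}. Such a basis contains all cluster monomials. For $A_q(\mathfrak n(w))$ it is the upper global basis, up to localization and rescaling \cite{Q20}. It was constructed for most cluster algebras of Lie-theoretic origin in \cite{Q20,Q24}. Recently Fei and Liu \cite{FL} proved that it exists for every skew-symmetrizable exchange matrix with a reddening sequence.

This hypothesis, also called injective-reachability, is not only needed in the proofs. The definition of a triangular basis refers to the seed at the end of the reddening sequence. The hypothesis fails for once-punctured closed surfaces, for the oriented triangle with $a\ge2$ arrows on each side, and for every quiver containing one of these as a full subquiver (see \cite{Mu16}). In those cases one has the theta functions of \cite{GHKK,DM21}, but they differ from the upper global basis already for the Kronecker quiver.

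\medskip
In this paper we remove the hypothesis. Put $v=q^{1/2}$. For a seed $t$, let $X_t^a$ $(a\in M=\Z^J)$ be the normalized Laurent monomials, so that $X_t^aX_t^b=v^{\la_t(a,b)}X_t^{a+b}$. The cluster monomials of $t$ are the $X_t^h$ with $h\in M^+$, which means that the exponents at the exchangeable indices are non-negative. A tropical point $g$ has a coordinate vector $g_t\in M$ in each seed. The upper cluster algebra $\U$ lies in an algebra $\hU$, whose elements $F$ have a formal Laurent expansion $F_t$ in each seed (Definition \ref{def:Uhat}).

We first attach to every seed a series $S_t$, which we call the \emph{vacuum series}. It is congruent to $1$ modulo $v$, and it transforms under mutation by quantum dilogarithms (Theorem \ref{th:S}). In general it is not the series given by the cluster scattering diagram, because the latter may have poles at $v=0$ (Example \ref{ex:triangle}). We remove these poles by adding incoming walls, and prove that the result is still compatible with all mutations. This is the main step. It leads to the following theorem (Theorems \ref{th:inv} and \ref{th:mult}, Proposition \ref{prop:exp}).

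\begin{maintheorem}
Let $\U$ be the quantum upper cluster algebra of an arbitrary compatible pair. For each tropical point $g$ there is a unique bar-invariant $L_g\in\hU$ such that
\[
(L_g)_t\,S_t\equiv X_t^{g_t}\pmod v\qquad\text{for every seed $t$.}
\]
The family $\B=\{L_g\}$ has the following properties.
\begin{enumerate}[\rm(i)]
\item In every seed $t$, the element $L_g$ is pointed at $g_t$.
\item Every $F\in\hU$ has a unique expansion $F=\sum_g c_gL_g$, with $c_g\in\Z[v^{\pm1}]$, which converges in every seed.
\item Every quantum cluster monomial belongs to $\B$.
\item For every seed $t$ and $h\in M^+$ we have
\[
v^{-\la_t(h,g_t)}X_t^h\,L_g\in L_{g'}+\sum_{f_t\prec_t g'_t}v\Z[v]\,L_f,\qquad\text{where } g'_t=g_t+h.
\]
\item The series $S_tX_t^{-h}S_t^{-1}$ $(h\in M^+)$ belong to $\B$, and right multiplication by them has the same triangularity.
\end{enumerate}
\end{maintheorem}

The elements in (v) take the place of the cluster monomials at the end of a reddening sequence. We draw three consequences.
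\begin{enumerate}[\rm(B1)]
\item The product of two cluster monomials has the form conjectured by Leclerc (Corollary \ref{cor:leclerc}).
\item The basis is compatible with freezing and with isomorphisms of seeds (Proposition \ref{prop:funct}).
\item If a reddening sequence exists, then $\hU=\U$ and $\B$ is the common triangular basis (Corollary \ref{cor:red}). This recovers the existence theorem of \cite{FL}.
\end{enumerate}

We should say what is not proved. Without a reddening sequence, we only give a criterion for $L_g$ to be a Laurent polynomial (Proposition \ref{prop:laurent}). We do not decide whether every $L_g$ occurring in a product of cluster variables is one. We also prove no positivity statement and construct no monoidal category.

Several ideas come from elsewhere. The products $F\cdot S$, with $S$ a Donaldson--Thomas series, and their behavior under mutation appear in the physics of Schur indices \cite{CGS,AG}; see also \cite{Ga} for a related framework. The description of a series by its incoming walls is due to Kontsevich and Soibelman \cite{KS14}. Theorem \ref{th:S} is modeled on the mutation invariance of scattering diagrams \cite[Theorem 1.24]{GHKK}, and our correction of the incoming walls resembles the minimal modification of \cite{MPS}. A crystal lattice common to all seeds is constructed in \cite{FL} in the reddening case. The proofs below use only the basic facts of \cite{BZ05} recalled in Section 1.1.

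\medskip
The sections are arranged as follows. Section 1 fixes notation, studies a single mutation and defines $\hU$. Section 2 constructs the vacuum series. In Section 3 we construct the basis and prove the Main Theorem. Section 4 is about Laurent polynomiality.

\section{Quantum cluster algebras and formal series}

\subsection{Quantum seeds}
Fix a finite set $J=\Jex\sqcup\Jfr$ with $\Jex\neq\emptyset$, and positive integers $d_j$ $(j\in\Jex)$. Set
\[
M=\Z^J,\quad N=\Z^{\Jex},\quad N^+=\N^{\Jex},\quad M^+=\N^{\Jex}\oplus\Z^{\Jfr},
\]
and $\langle a,\gamma\rangle=\sum_{j\in\Jex}d_ja_j\gamma_j$ for $a\in M$, $\gamma\in N$. The unit vectors are denoted by $e_j$. We write $\alpha\le\beta$ if $\beta-\alpha\in N^+$, and $|\beta|=\sum_j\beta_j$. The operation $[x]_+=\max(x,0)$ is applied to vectors entrywise.

We use the rings $\A=\Z[v^{\pm1}]$, $\OO=\Z[[v]]$ and $\K=\Z((v))$. If $\A^{\rm sym}\subset\A$ denotes the invariants of $v\mapsto v^{-1}$, then
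\begin{equation}\label{eq:sym}
\K=\A^{\rm sym}\oplus v\OO .
\end{equation}

A \emph{compatible pair} consists of a skew-symmetric form $\la\colon M\times M\to\Z$ and an integer matrix $\tB=(b_{ij})\colon N\to M$ such that
\[
\la(a,\tB\gamma)=\langle a,\gamma\rangle\qquad(a\in M,\ \gamma\in N).
\]
The convention of \cite{BZ05} differs by the sign of $\tB$, which does not affect the algebra. The map $\tB$ is injective, and $\omega(\gamma,\gamma')=\langle\tB\gamma,\gamma'\rangle$ is skew-symmetric. The quantum torus $\T$ has the $\A$-basis $\{X^a\}_{a\in M}$, with $X^aX^{a'}=v^{\la(a,a')}X^{a+a'}$. We put $Y^\gamma=X^{\tB\gamma}$. Then
\begin{equation}\label{eq:XY}
X^aY^\gamma=v^{\langle a,\gamma\rangle}X^{a+\tB\gamma},\qquad
Y^\gamma X^a=v^{-\langle a,\gamma\rangle}X^{a+\tB\gamma}.
\end{equation}
The bar involution is the ring anti-automorphism which fixes each $X^a$ and sends $v$ to $v^{-1}$.

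For $k\in\Jex$ put $b=\tB e_k$. Define linear involutions $\eta_\pm$ of $M$ and $\zeta_\pm$ of $N$ by
\begin{align*}
\eta_\pm e_k&=-e_k+[\pm b]_+,&\eta_\pm e_i&=e_i\quad(i\ne k),\\
\zeta_\pm e_k&=-e_k,&\zeta_\pm e_j&=e_j+[\mp b_{kj}]_+e_k\quad(j\ne k).
\end{align*}
The mutation in direction $k$ is the pair
\[
\la'(a,a')=\la(\eta_\pm a,\eta_\pm a'),\qquad \tB'=\eta_\pm\tB\zeta_\pm .
\]
It does not depend on the sign, and it is compatible with the same $d_j$ \cite{BZ05}. We mark the objects attached to it by a prime. We have $b'=-b$, $b'_{kj}=-b_{kj}$ and $\eta'_\pm=\eta_\mp$. There are ring isomorphisms
\[
\iota_\pm\colon\T'\to\T,\qquad X'^a\mapsto X^{\eta_\pm a},\quad Y'^\gamma\mapsto Y^{\zeta_\pm\gamma}.
\]
The skew fields of fractions of $\T$ and $\T'$ are identified, in a different way, by
\[
X'^{e_i}=X^{e_i}\quad(i\ne k),\qquad X'^{e_k}=X^{\eta_+e_k}+X^{\eta_-e_k}.
\]

Iterating, we obtain a \emph{seed} $(\la_t,\tB_t,\T_t)$ for each vertex $t$ of the tree whose edges at each vertex are labeled by $\Jex$. All the $\T_t$ lie in one skew field, and $\U=\bigcap_t\T_t$ is the \emph{quantum upper cluster algebra}. The \emph{cluster monomials} $X_t^h$ $(h\in M^+)$ belong to $\U$ by the quantum Laurent phenomenon \cite{BZ05}. We often drop the index $t$.

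For an edge from $t$ to $t'$ labeled $k$, define $\phi\colon M\to M$ by
\[
\phi(a)=\eta_+a\ \text{ if }a_k\ge0,\qquad \phi(a)=\eta_-a\ \text{ if }a_k\le0 .
\]
Its inverse is the corresponding map for the reversed edge. A \emph{tropical point} is a family $g=(g_t)_t$ with $g_{t'}=\phi(g_t)$ for all edges. It is determined by any one $g_t$, which can be arbitrary.

\subsection{Formal series}
Fix a seed, and write $a'\preceq a$ if $a'\in a+\tB N^+$. A subset of $M$ is \emph{bounded} if it lies in a finite union of cones $a+\tB N^+$. For $R=\A$ or $\K$, let $\hT(R)$ be the ring of formal sums $\sum c_aX^a$ $(c_a\in R)$ with bounded support. Such a sum is \emph{pointed} at $a$ if it has the form $X^a+\sum_{a'\prec a}c_{a'}X^{a'}$.

We need a larger ring, adapted to an index $k\in\Jex$. Put $b=\tB e_k$ and call the cosets $a+\Z b$ \emph{strings}. A subset of $M$ is \emph{$k$-bounded} if it lies in a finite union of sets $a+\Z b+\tB N^+$, and its intersection with each string lies in a set $a+\N b$. The formal sums with $k$-bounded support form a ring $\tT^k(R)\supset\hT(R)$. Each string of a product is computed from finitely many strings of the factors. In a $k$-bounded set only finitely many elements are $\succeq$ a given one, so we can argue by induction along $\preceq$.

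We call a formal sum \emph{regular} if its coefficients lie in $\OO$. We write $F\equiv F'$ if all coefficients of $F-F'$ lie in $v\OO$. Induction along $\preceq$ gives the following lemma.

\begin{lemma}\label{lem:tri}
For each $a\in M$ let $\Psi_a\in\hT(R)$ be pointed at $a$.
\begin{enumerate}[\rm(i)]
\item Each $F\in\tT^k(R)$ is uniquely a sum $\sum c_a\Psi_a$ $(c_a\in R)$ over a $k$-bounded set. This set lies in $\supp F+\tB N^+$.
\item Assume $\Psi_a\equiv X^a$ for all $a$. Then $F$ is regular if and only if all $c_a\in\OO$, and in that case $F\equiv\sum c_aX^a$.
\end{enumerate}
\end{lemma}

\subsection{A single mutation}
Fix an edge from $t$ to $t'$ labeled $k$. Put $u=v^{d_k}$, $Y=Y^{e_k}$ and
\[
\E=\E_k=\prod_{j\ge0}(1+u^{2j+1}Y)^{-1}=\sum_{n\ge0}\frac{(-u)^nY^n}{(1-u^2)\cdots(1-u^{2n})}\in\hT(\K).
\]
Let $a\in M$ and $r=|a_k|$. From $YX^a=u^{-2a_k}X^aY$ and the $q$-binomial theorem we get
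\begin{equation}\label{eq:conj}
\sum_{n=0}^r\qbin rn_uX^{a+nb}=
\begin{cases}\E^{-1}X^a\E&\text{if }a_k\ge0,\\ \E X^a\E^{-1}&\text{if }a_k\le0,\end{cases}
\end{equation}
where $\qbin rn_u$ is the bar-invariant $u$-binomial coefficient. Define
\[
Z_a=X^a\ \text{ if }a_k\ge0,\qquad Z_a=\E X^a\E^{-1}\ \text{ if }a_k\le0 .
\]
This is a bar-invariant element of $\T$, pointed at $a$ and supported on one string. By \eqref{eq:XY}, in both cases
\begin{equation}\label{eq:ZE}
Z_a\E=\sum_{n\ge0}\frac{(-1)^nu^{n(r+1)}}{(1-u^2)\cdots(1-u^{2n})}X^{a+nb}\equiv X^a .
\end{equation}

Let $\V_{t,k}(R)$ be the set of those $\sum c_aZ_a\in\tT^k(R)$ which have only finitely many non-zero $c_a$ on each string.

\begin{lemma}\label{lem:edge}
\begin{enumerate}[\rm(i)]
\item $\V_{t,k}(R)$ is a subring of $\tT^k(R)$.
\item The map $\mu(F)=\iota_-^{-1}(\E^{-1}F\E)$ is a ring isomorphism $\V_{t,k}(R)\to\V_{t',k}(R)$, and $\mu(\sum c_aZ_a)=\sum c_aZ'_{\phi(a)}$. Its inverse is the map $\mu'$ attached to the reversed edge.
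\item In the skew field we have $Z_a=Z'_{\phi(a)}$. If $F\in\T_t\cap\T_{t'}$ has the expansions $F_t$ and $F_{t'}$, then $F_t\in\V_{t,k}(\A)$ and $\mu(F_t)=F_{t'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinate $a_k$ is constant on a string. Hence, by \eqref{eq:conj}, $F$ lies in $\V_{t,k}(R)$ if and only if both $F$ and $\E^{-1}F\E$ have finitely many terms on each string. This gives (i).

The map $\iota_-^{-1}$ sends strings to strings, reversing their direction. Since $\zeta_-$ preserves $N^++\Z e_k$, it induces a ring isomorphism between the series with finite strings in $\tT^k_t$ and in $\tT^k_{t'}$. If $a_k\le0$, then $\mu(Z_a)=X'^{\eta_-a}=Z'_{\phi(a)}$. If $a_k=r\ge0$, then $\eta_-a+rb=\eta_+a$, and so
\[
\mu(Z_a)=\sum_n\qbin rn_uX'^{\eta_+a+(r-n)b'}=Z'_{\phi(a)} .
\]
This proves (ii).

The ring homomorphism $F'\mapsto\E\,\iota_-(F')\,\E^{-1}$ from $\T'$ to $\tT^k(\K)$ sends $X'^{\pm e_i}$ $(i\neq k)$ and $X'^{e_k}$ to their expansions in $\T$. So it does the same for the $\A$-algebra they generate. This gives $Z_a=Z'_{\phi(a)}$ for $a_k\le0$, and the case $a_k\ge0$ follows by exchanging $t$ and $t'$. If $F\in\T\cap\T'$, then $X'^{re_k}F$ lies in that algebra for large $r$. Canceling the invertible image of $X'^{re_k}$, we get $F_t=\E\,\iota_-(F_{t'})\,\E^{-1}$. This proves (iii).
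\end{proof}

\begin{definition}\label{def:Uhat}
The \emph{formal upper cluster algebra} $\hU$ is the set of families $F=(F_t)_t$, with $F_t\in\hT_t(\A)$, such that $F_t\in\V_{t,k}(\A)$ and $\mu(F_t)=F_{t'}$ for every edge from $t$ to $t'$ labeled $k$.
\end{definition}

By Lemma \ref{lem:edge}, $\hU$ is an $\A$-algebra with a bar involution, each map $F\mapsto F_t$ is injective, and $\U\subset\hU$. If one $F_t$ is a Laurent polynomial, then it is a finite combination of the $Z_a$. Hence all $F_{t'}$ are Laurent polynomials, and $F\in\U$.

\section{The vacuum series}

\subsection{Incoming exponents}
Fix a seed. Let $G$ be the group of series $H=1+\sum_{\gamma\in N^+\setminus\{0\}}H_\gamma Y^\gamma$ with $H_\gamma\in\K$. For a submonoid $P\subset N^+$, let $G(P)$ be the subgroup of series supported on $P$. Infinite products are taken with respect to the degree $|\gamma|$.

For $c=\sum c_iv^i\in\K$ put
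\[
\Exp(cY^\alpha)=\prod_i(1-v^iY^\alpha)^{-c_i}=\exp\sum_{j\ge1}\frac{c(v^j)}{j}Y^{j\alpha}\in G .
\]
Every element of $G(P)$ is a convergent ordered product of such elements with $\alpha\in P$, as one sees by induction on the degree.

Let $\theta\colon N\to\Z$ be linear. Every $H\in G$ has a unique factorization
\begin{equation}\label{eq:fact}
H=H_<\,H_=\,H_>
\end{equation}
whose factors have their non-constant terms in $\{\theta<0\}$, $\{\theta=0\}$ and $\{\theta>0\}$, respectively. Indeed, $H_\gamma$ equals the coefficient of $Y^\gamma$ in the factor selected by the sign of $\theta(\gamma)$, plus an expression in lower coefficients. The same induction shows that the factors lie in $G(P)$ if $H$ does.

Let $\beta\in N^+\setminus\{0\}$ and take $\theta=\omega(\beta,\cdot)$. Let $\pi$ be the operation which keeps only the terms on the ray $\Q_{>0}\beta$. Suppose that $\theta(\alpha)=\theta(\alpha')=0$ and that $\alpha+\alpha'$ lies on this ray. Then $\omega(\alpha,\alpha')=\omega(\alpha,\alpha+\alpha')=0$. So $\pi$ kills the commutators of series supported on $\ker\theta$. By the Baker--Campbell--Hausdorff formula, $\pi\circ\log$ is a homomorphism from $G(N^+\cap\ker\theta)$ to an additive group.

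For $H\in G$ we can write uniquely
\[
\pi\log H_==\sum_{\alpha\in N\cap\Q_{>0}\beta}\log\Exp(c_\alpha Y^\alpha),\qquad c_\alpha\in\Q((v)).
\]
We call $w_\beta(H):=c_\beta$ the \emph{incoming exponent} of $H$ at $\beta$. The map $w_\beta$ is additive on $G(N^+\cap\ker\theta)$. If $H_=$ is written as a product of elements $\Exp(cY^\alpha)$ with $\theta(\alpha)=0$, then $w_\beta(H)$ is the sum of the exponents $c$ of the factors with $\alpha=\beta$. In particular $w_\beta(H)\in\K$.

\begin{lemma}\label{lem:w}
Let $H\in G$ and $\beta\in N^+\setminus\{0\}$.
\begin{enumerate}[\rm(i)]
\item $w_\beta(H)-H_\beta$ depends only on the $H_\alpha$ with $\alpha<\beta$.
\item If $H\in G(P)$ and $\beta\notin P$, then $w_\beta(H)=0$.
\item Let $\beta\notin\N e_k$. If $\omega(\beta,e_k)\ge0$, then $w_\beta(H\E_k)=w_\beta(H)$. If $\omega(\beta,e_k)\le0$, then $w_\beta(\E_kH)=w_\beta(H)$.
\end{enumerate}
\end{lemma}

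\begin{proof}
(i) We may compute modulo the ideal spanned by the $Y^\alpha$ with $\alpha\not\le\beta$. There, adding $c$ to $H_\beta$ multiplies both $H$ and $H_=$ by the central element $1+cY^\beta=\Exp(cY^\beta)$.

(ii) The factor $H_=$ is a product of elements $\Exp(cY^\alpha)$ with $\alpha\in P\cap\ker\theta$.

(iii) If $\omega(\beta,e_k)>0$, then $\E_k$ is absorbed by $H_>$. If $\omega(\beta,e_k)=0$, then
\[
H\E_k=H_<\,(H_=\E_k)\,(\E_k^{-1}H_>\E_k)
\]
is the factorization \eqref{eq:fact}, and $w_\beta(\E_k)=0$ by (ii). The second assertion is symmetric.
\end{proof}

\subsection{Definition of the vacuum series}
For $\beta\in N\setminus\{0\}$ put
\[
n(\beta)=\gcd_j(d_j\beta_j),\qquad m(\beta)=n(\beta)/\gcd_j(\beta_j).
\]
Since $n(\beta)\Z=\la(M,\tB\beta)$, both numbers are unchanged when $\beta$ is replaced by $\zeta_\pm\beta$. Let $\W_\beta\subset\K$ be the $\Z$-span of
\[
\frac{v^j+v^{-j}}{v^{-m}-v^{m}}\qquad(j\ge m=m(\beta)).
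\]
These series begin with $v^{m-j}$. Therefore
\begin{equation}\label{eq:W}
\K=\W_\beta\oplus v\OO .
\end{equation}
We refer to the sets $\N e_j$ $(j\in\Jex)$ as the \emph{axes}.

\begin{definition}
The \emph{vacuum series} $S=S_t$ of the seed $t$ is the element of $G$ such that
\begin{enumerate}[\rm(S1)]
\item the restriction of $S$ to each axis $\N e_j$ is $\E_j$;
\item $S_\beta\in v\OO$ and $w_\beta(S)\in\W_\beta$ for every $\beta\in N^+$ off the axes.
\end{enumerate}
\end{definition}

By Lemma \ref{lem:w}(i) and \eqref{eq:W}, these conditions determine the coefficients $S_\beta$ one after another. So $S$ exists and is unique. Note that $S\equiv1$.

\begin{example}\label{ex:triangle}
Let $\Jex=\{1,2,3\}$, $d_j=1$ and $\omega(e_1,e_2)=\omega(e_2,e_3)=\omega(e_3,e_1)=a>0$. Put $s=-v/(1-v^2)$. The restriction of $S$ to the indices $1,2$ is $\E_1\E_2$, and similarly for the other pairs. So $S_{e_i}=s$, and $S_{e_i+e_j}=s^2v^a$ for $i\ne j$. The vector $\delta=e_1+e_2+e_3$ lies in the kernel of $\omega$. Hence $w_\delta(S)$ is the coefficient of $Y^\delta$ in $\log S$, which gives
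\[
S_\delta=w_\delta(S)+\frac{v^{3-a}-2v^{3+a}}{(1-v^2)^3}.
\]
The cluster scattering diagram corresponds to the choice $w_\beta=0$ off the axes. For $a\ge3$ this choice is incompatible with $S\equiv1$, and for $a\ge4$ it produces a pole at $v=0$. For $a=3$, condition (S2) gives $w_\delta(S)=-(v+v^{-1})/(v^{-1}-v)$.
\end{example}

\subsection{Mutation of the vacuum series}

\begin{theorem}\label{th:S}
For every edge from $t$ to $t'$ labeled $k$, we have
\[
S_t\E_k^{-1}\in\V_{t,k}(\K)\qquad\text{and}\qquad \mu(S_t\E_k^{-1})=S_{t'}\,\E_k'^{\,-1}.
\]
\end{theorem}

\begin{proof}
Write $S=S_t=S^+\E=\E S^-$. For $\beta\in N$ put
\[
p_\pm(\beta)=\sum_j[\mp b_{kj}]_+\beta_j,\qquad \sigma(\beta)=p_-(\beta)-p_+(\beta)=(\tB\beta)_k .
\]
These numbers depend only on $\beta$ modulo $\Z e_k$, and $\omega(\beta,e_k)=d_k\sigma(\beta)$. Consider the monoids
\[
P_\pm=\{\beta\in N^+\mid\beta_k\le p_\pm(\beta)\}.
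\]
The $k$-th coordinate of $\zeta_\pm\beta$ is $p_\pm(\beta)-\beta_k$. Hence $\zeta_\pm P_\pm=P_\pm$.

\smallskip\noindent
\emph{Step 1.} Expand $S^+=\sum_{\beta\in N^+}c_\beta Z_{\tB\beta}$. By (S1), we have $c_0=1$ and $c_{re_k}=0$ for $r>0$. Since $\sum c_\beta Z_{\tB\beta}\E=S\equiv1$, Lemma \ref{lem:tri}(ii) and \eqref{eq:ZE} give
\begin{equation}\label{eq:c}
c_\beta\in v\OO\qquad(\beta\ne0).
\end{equation}
We have $S^-=\E^{-1}S^+\E$. So the definition of $Z_a$ and Lemma \ref{lem:w}(iii) give, for $\beta\in N^+\setminus\N e_k$,
\begin{equation}\label{eq:side}
c_\beta=S^\pm_\beta\quad\text{and}\quad w_\beta(S)=w_\beta(S^\pm)\qquad\text{if }\pm\sigma(\beta)\ge0 .
\end{equation}

\smallskip\noindent
\emph{Step 2.} We claim that $c_\beta=0$ unless $\beta\in P_+\cap P_-$.

First let $\alpha\in P_+\cap P_-$. Then $Z_{\tB\alpha}$ is supported on $P_+$, and $\E^{-1}Z_{\tB\alpha}\E$ is supported on $P_-$. Indeed, if $\sigma(\alpha)\ge0$, the first is $Y^\alpha$. By \eqref{eq:conj}, the second involves only the $\alpha+ne_k$ with $0\le n\le\sigma(\alpha)$, and $\alpha_k+\sigma(\alpha)\le p_+(\alpha)+\sigma(\alpha)=p_-(\alpha)$. The case $\sigma(\alpha)\le0$ is symmetric.

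Now let $\beta$ be a counterexample to the claim which is minimal for $\le$. Then $\beta_k>0$ and $\beta\notin\N e_k$, so $\beta$ is off the axes. Choose the sign so that $\pm\sigma(\beta)\ge0$. Then $p_\pm(\beta)$ is the smaller of $p_+(\beta)$ and $p_-(\beta)$, so $\beta\notin P_\pm$.

By minimality and the previous paragraph, $S^\pm_\alpha=0$ for all $\alpha<\beta$ outside $P_\pm$. Let $H\in G(P_\pm)$ be obtained from $S^\pm$ by deleting the terms outside $P_\pm$. By Lemma \ref{lem:w}(i), (ii) and \eqref{eq:side},
\[
w_\beta(S)=w_\beta(S^\pm)=S_\beta^\pm+w_\beta(H)=c_\beta .
\]
Hence $c_\beta\in\W_\beta\cap v\OO=0$ by (S2) and \eqref{eq:c}. This contradiction proves the claim.

The set $P_+\cap P_-$ meets each coset of $\Z e_k$ in a finite set. It follows that $S^+\in\V_{t,k}(\K)$. We have also shown that $S^\pm\in G(P_\pm)$.

\smallskip\noindent
\emph{Step 3.} Put
\[
T^+=\mu(S^+),\qquad T=T^+\E',\qquad T^-=\E'^{-1}T .
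\]
We have to prove that $T=S_{t'}$. By the definition of $\mu$, we have $T^+=\iota_-^{-1}(S^-)$. Since $\mu'(T^+)=S^+$ and $\iota'_-=\iota_+^{-1}$, we also have $T^-=\iota_+^{-1}(S^+)$. Thus
\begin{equation}\label{eq:T}
T^\mp=\iota_\pm^{-1}(S^\pm)\in G'(P_\pm).
\end{equation}
In particular $T\in G'$. We check (S1) and (S2) for $T$.

Restriction to an axis is multiplicative on $G'$. The restriction of $T^+$ to $\N e_k$ is $1$, so that of $T$ is $\E'$. For $j\ne k$, the series $T$, $T^+$ and $T^-$ have the same restriction to $\N e_j$, and so do $S$, $S^+$ and $S^-$. Choose the sign so that $\pm b_{kj}\ge0$. Then $\zeta_\pm e_j=e_j$, and \eqref{eq:T} shows that the restriction of $T$ is $\E'_j$. This proves (S1).

We have $T=\sum c_\beta Z'_{\phi(\tB\beta)}\E'$. Hence $T\equiv1$ by \eqref{eq:c} and \eqref{eq:ZE}.

Finally let $\beta'\in N^+$ be off the axes, and choose the sign so that $\pm\sigma(\beta')\ge0$. Since $\omega'(\beta',e_k)=-d_k\sigma(\beta')$, Lemma \ref{lem:w}(iii) gives $w'_{\beta'}(T)=w'_{\beta'}(T^\mp)$. If $\beta'\notin P_\pm$, this is $0$ by Lemma \ref{lem:w}(ii).

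Otherwise put $\beta=\zeta_\pm\beta'\in P_\pm$, so that $\sigma(\beta)=\sigma(\beta')$. The isomorphism $\iota_\pm\colon G'(P_\pm)\to G(P_\pm)$ is induced by $\zeta_\pm$, which carries $\omega'$ to $\omega$. It therefore respects \eqref{eq:fact}, $\log$ and $\Exp$. By \eqref{eq:T} and \eqref{eq:side},
\[
w'_{\beta'}(T^\mp)=w_\beta(S^\pm)=w_\beta(S).
\]
The vector $\beta$ is off the axes. Indeed, $\beta\notin\N e_k$ because $\beta'\notin\Z e_k$. If $\beta=re_j$ with $j\ne k$, then $\pm b_{kj}\ge0$, and so $\beta'=\beta$, which is excluded. Hence $w'_{\beta'}(T)\in\W_\beta=\W_{\beta'}$, and (S2) holds.
\end{proof}

\subsection{Integrality and unitarity}
Put $\A_\beta=(1-v^{2n(\beta)})^{-1}\A$. Since $m(\beta)$ divides $n(\beta)$, we have $\W_\beta\subset\A_\beta$.

\begin{prop}\label{prop:unit}
For every $a\in M$, the series $SX^aS^{-1}$ is a bar-invariant element of $\hT(\A)$.
\end{prop}

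\begin{proof}
Let $G^{\rm int}$ be the closed subgroup of those $H\in G$ with $HX^aH^{-1}\in\hT(\A)$ for all $a$. It contains the $\E_j$. We make two observations.

(a) If $c\in\A_\beta$, then $\Exp(cY^\beta)\in G^{\rm int}$. Indeed, this element conjugates $X^a$ to $X^a\Exp\bigl(c\,(v^{-2\langle a,\beta\rangle}-1)Y^\beta\bigr)$, and the new exponent lies in $\A$.

(b) If $H\in G^{\rm int}$ has no terms of degree $1,\dots,r-1$, then $H_\beta\in\A_\beta$ for $|\beta|=r$. Indeed, conjugating $X^{e_j}$ gives $H_\beta(v^{2d_j\beta_j}-1)\in\A$ for all $j\in\Jex$. The elements $v^{2d_j\beta_j}-1$ generate the ideal $(v^{2n(\beta)}-1)$ of $\A$.

Let $H\in G^{\rm int}$. Using (a) and (b), we can build the three factors in \eqref{eq:fact} degree by degree as products of elements $\Exp(cY^\alpha)$ with $c\in\A_\alpha$. Hence $w_\beta(H)\in\A_\beta$ for all $\beta$.

We have $w_\beta(S)\in\A_\beta$ as well: off the axes by (S2), and on the axes because $\E_j\in G^{\rm int}$. Suppose that $H\in G^{\rm int}$ agrees with $S$ in degrees $<r$. For $|\beta|=r$, Lemma \ref{lem:w}(i) gives
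\[
S_\beta-H_\beta=w_\beta(S)-w_\beta(H)\in\A_\beta .
\]
By (a), we can modify $H$ inside $G^{\rm int}$ so that it agrees with $S$ in degree $r$ too. Therefore $S\in G^{\rm int}$.

The elements of $G^{\rm int}$ have coefficients in $\Q(v)$, so we can apply the bar involution to them. The map $H\mapsto H^*=\overline H{}^{\,-1}$ is multiplicative and sends $\Exp(cY^\alpha)$ to $\Exp(-\bar cY^\alpha)$. So it preserves $G^{\rm int}$ and the factorization \eqref{eq:fact}, and $w_\beta(H^*)=-\overline{w_\beta(H)}$.

The elements of $\W_\beta$ change sign under the bar involution. Also $\E_j^*=\E_j$, because
\[
\log\E_j=\sum_{r\ge1}\frac{(-1)^r\,Y^{re_j}}{r\,(v^{-rd_j}-v^{rd_j})}.
\]
Thus $w_\beta(S^*)=w_\beta(S)$ for all $\beta$, and $S^*=S$ by Lemma \ref{lem:w}(i). In other words $\overline S=S^{-1}$. This implies that $SX^aS^{-1}$ is bar-invariant.
\end{proof}

\section{Upper global bases}

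\subsection{Construction in one seed}

\begin{lemma}\label{lem:KL}
Let $t$ be a seed and $a\in M$. There is a bar-invariant $L_a^t\in\hT_t(\A)$, pointed at $a$, with $L_a^tS_t\equiv X^a$. For every $k$, it is the only bar-invariant element of $\tT_t^k(\A)$ satisfying this congruence.
\end{lemma}

\begin{proof}
Put $L=\sum_{\gamma\in N^+}\ell_\gamma X^{a+\tB\gamma}$ with $\ell_0=1$. The coefficient of $X^{a+\tB\gamma}$ in $LS$ is
\begin{equation}\label{eq:rec}
\ell_\gamma+\sum_{0\le\alpha<\gamma}v^{\langle a,\gamma-\alpha\rangle+\omega(\alpha,\gamma)}\,\ell_\alpha S_{\gamma-\alpha}.
\end{equation}
By \eqref{eq:sym}, we can choose $\ell_\gamma\in\A^{\rm sym}$ recursively so that \eqref{eq:rec} lies in $v\OO$ for $\gamma\ne0$.

Let $D$ be the difference of two solutions in $\tT^k(\A)$. If $D\neq0$, its support has a maximal element. The corresponding coefficient of $D$ is also a coefficient of $DS\equiv0$. So it lies in $\A^{\rm sym}\cap v\OO=0$, a contradiction.
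\end{proof}

\subsection{Independence of the seed}

\begin{theorem}\label{th:inv}
For every edge from $t$ to $t'$ labeled $k$, we have $L_a^t\in\V_{t,k}(\A)$ and $\mu(L_a^t)=L_{\phi(a)}^{t'}$. Hence $L_g:=(L^t_{g_t})_t$ belongs to $\hU$ for every tropical point $g$.
\end{theorem}

\begin{proof}
By Theorem \ref{th:S}, we have $S^+=S_t\E^{-1}\in\V_{t,k}(\K)$. The part of $S^+$ on the string through $0$ is $1$. We construct a bar-invariant $L\in\V_{t,k}(\A)$, supported on $a+\Z b+\tB N^+$, such that
\begin{equation}\label{eq:LS}
LS^+=\sum_fc_fZ_f\qquad\text{with } c_f\in\delta_{f,a}+v\OO .
\end{equation}
We proceed one string at a time, in the order in which the strings are reached from $a+\Z b$ by adding elements of $\tB N^+$. On the string through $a$ we take $Z_a$.

On a later string $\xi$, the part of $LS^+$ is $L_\xi+R_\xi$. Here $L_\xi$ is the part of $L$ on $\xi$, and $R_\xi$ is a finite sum of products of earlier strings of $L$ with strings of $S^+$. By Lemma \ref{lem:edge}(i), $R_\xi$ is a \emph{finite} $\K$-linear combination of the $Z_f$ with $f\in\xi$. By \eqref{eq:sym}, there is a finite $\A^{\rm sym}$-linear combination $L_\xi$ of these $Z_f$ for which \eqref{eq:LS} holds on $\xi$. This constructs $L$.

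Multiply \eqref{eq:LS} by $\E$ on the right. By \eqref{eq:ZE} we get $LS_t\equiv X^a$, and so $L=L_a^t$ by Lemma \ref{lem:KL}.

Now apply $\mu$ to \eqref{eq:LS}. By Theorem \ref{th:S} and \eqref{eq:ZE},
\[
\mu(L)\,S_{t'}=\sum_fc_fZ'_{\phi(f)}\E'\equiv X'^{\phi(a)} .
\]
The element $\mu(L)\in\tT^k_{t'}(\A)$ is bar-invariant. Hence it equals $L^{t'}_{\phi(a)}$, again by Lemma \ref{lem:KL}.
\end{proof}

Together with Lemma \ref{lem:KL}, this proves the existence and uniqueness of $L_g$, as well as part (i) of the Main Theorem. The next proposition is part (ii).

\begin{prop}\label{prop:exp}
For $F\in\hU$ there are unique $c_g(F)\in\A$ such that, for every seed $t$, the set $\{g_t\mid c_g(F)\ne0\}$ is bounded and $F_t=\sum_gc_g(F)L^t_{g_t}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:tri}(i), there is a unique expansion $F_t=\sum c_aL_a^t$ in each seed. Consider an edge from $t$ to $t'$ labeled $k$. The series $F_t$ and $L_a^t$ lie in $\V_{t,k}(\A)$, and the part of $L_a^t$ on the string through $a$ is $Z_a$. By induction on the strings, only finitely many $c_a$ are non-zero on each string.

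We may therefore apply $\mu$ term by term, and we obtain $F_{t'}=\sum c_aL^{t'}_{\phi(a)}$. Since $\phi(a)\in\eta_-a+\Z b'$, this is a sum over a $k$-bounded set for $t'$. By Lemma \ref{lem:tri}(i), it is the expansion of $F_{t'}$.
\end{proof}

We define the \emph{crystal lattice}
\[
\LL=\{F\in\hU\mid c_g(F)\in\Z[v]\text{ for all }g\}.
\]
Apply Lemma \ref{lem:tri}(ii) with $\Psi_a=L_a^tS_t$. It shows that, for any one seed $t$,
\begin{equation}\label{eq:lattice}
F\in L_g+v\LL\iff F_tS_t\equiv X_t^{g_t}.
\end{equation}

\subsection{Multiplication by cluster monomials}
Fix a seed $t$. For $a\in M$, write $L(a)$ for the element $L_g$ with $g_t=a$. The following theorem contains parts (iii)--(v) of the Main Theorem.

\begin{theorem}\label{th:mult}
Let $h\in M^+$ and $a\in M$.
\begin{enumerate}[\rm(i)]
\item $L(h)=X_t^h$.
\item The expansion of $I_t^h:=L(-h)$ in the seed $t$ is $S_tX_t^{-h}S_t^{-1}$.
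\item $v^{-\la_t(h,a)}X_t^h\,L(a)\in L(a+h)+\sum_{f\prec a+h}v\Z[v]\,L(f)$.
\item $v^{\la_t(a,h)}L(a)\,I_t^h\in L(a-h)+\sum_{f\prec a-h}v\Z[v]\,L(f)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Psi=\sum_{\gamma\in N^+}\Psi_\gamma X^{a+\tB\gamma}$ be pointed at $a$, with $\Psi\equiv X^a$. By \eqref{eq:XY},
\begin{align*}
v^{-\la(h,a)}X^h\,\Psi&=\sum_\gamma v^{\langle h,\gamma\rangle}\Psi_\gamma X^{a+h+\tB\gamma}\equiv X^{a+h},\\
v^{\la(a,h)}\,\Psi X^{-h}&=\sum_\gamma v^{\langle h,\gamma\rangle}\Psi_\gamma X^{a-h+\tB\gamma}\equiv X^{a-h},
\end{align*}
because $\langle h,\gamma\rangle\ge0$.

Take $\Psi=S$. We get $X^hS\equiv X^h$ and $(SX^{-h}S^{-1})S\equiv X^{-h}$. So (i) and (ii) follow from Lemma \ref{lem:KL}, Proposition \ref{prop:unit} and the injectivity of $F\mapsto F_t$.

Next take $\Psi=L_a^tS$, and note that $(L(a)I_t^h)_t\,S=\Psi X^{-h}$ by (ii). Then (iii) and (iv) follow from \eqref{eq:lattice}, since the two products are pointed at $a+h$ and $a-h$, respectively.
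\end{proof}

\begin{corollary}\label{cor:leclerc}
Let $x$ be a cluster monomial.
\begin{enumerate}[\rm(i)]
\item We have $xL_g\in v^\Z\B$ if and only if $xL_g\in v^\Z L_gx$.
\item Let $y$ be a cluster monomial with $xy\notin v^\Z\B$. Then there are distinct $L',L''\in\B$ and integers $r<s$ such that
\[
xy=v^rL'+v^sL''+\sum_{L\ne L',L''}c_LL,\qquad c_L\in v^{r+1}\Z[v]\cap v^{s-1}\Z[v^{-1}].
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) If $xL_g\in v^\Z\B$, apply the bar involution. Conversely, suppose that $x$ and $L_g$ commute up to a power of $v$. Comparing leading terms, we see that the left side of Theorem \ref{th:mult}(iii) is bar-invariant. So its coefficients in $v\Z[v]$ vanish.

(ii) Apply Theorem \ref{th:mult}(iii) in a seed containing $x$. One coefficient of $xy$, say that of $L'$, equals $v^r$, and all the others lie in $v^{r+1}\Z[v]$. Now apply it to $yx=\overline{xy}$ in a seed containing $y$. One coefficient of $xy$, say that of $L''$, equals $v^s$, and all the others lie in $v^{s-1}\Z[v^{-1}]$. If $L'=L''$, then $r=s$ and $xy=v^rL'$, which is excluded. Hence $L'\ne L''$ and $r<s$.
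\end{proof}

\begin{prop}\label{prop:funct}
\begin{enumerate}[\rm(i)]
\item The coefficient of $X^{a+\tB\gamma}$ in $L_a^t$ depends only on $\gamma$, the $d_j$, the principal part of $\tB_t$ and $(a_j)_{j\in\Jex}$. In particular, isomorphisms of seeds preserve $\B$.
\item Let $K\subset\Jex$. The part of $L_a^t$ supported on $a+\tB\,\N^K$ is the basis element of degree $a$ for the seed in which $\Jex\setminus K$ is frozen.
\end{enumerate}
\end{prop}

\begin{proof}
The coefficients of $S$ depend only on $\omega$ and the $d_j$, so (i) follows from \eqref{eq:rec}. By Lemma \ref{lem:w}(i), the restriction of $S$ to $\N^K$ is the vacuum series of the frozen seed. So (ii) also follows from \eqref{eq:rec}.
\end{proof}

\begin{remark}
Theorems \ref{th:S} and \ref{th:inv} use only two properties of the groups $\W_\beta$: they satisfy \eqref{eq:W}, and they are invariant under mutation. Our choice is a normalization for which Proposition \ref{prop:unit} holds as well. We do not claim that properties (i)--(iv) of the Main Theorem alone determine $\B$.
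\end{remark}

\section{Laurent polynomiality}

Put $\rho=\sum_{j\in\Jex}e_j\in M^+$. Theorem \ref{th:mult} controls left multiplication by cluster monomials. Right multiplication by them detects the elements of $\U$.

\begin{prop}\label{prop:laurent}
Let $F\in\hU$ and let $t$ be a seed. Then $F\in\U$ if and only if there are integers $C,C'$ such that
\[
F\,X_t^{r\rho}\in v^{-Cr-C'}\LL\qquad\text{for all large $r$.}
\]
In that case $\la_t(a,\rho)\ge-C$ for all $a\in\supp F_t$.
\end{prop}

\begin{proof}
Write $F_t=\sum F_aX^a$, so that
\[
F_tX^{r\rho}=\sum_av^{r\la(a,\rho)}F_aX^{a+r\rho}.
\]
If $F\in\U$ and $r$ is large, this is a finite combination of cluster monomials. The condition then holds by Theorem \ref{th:mult}(i).

Conversely, assume the condition, and fix $a\in\supp F_t$. Only finitely many $f\in\supp F_t+\tB N^+$ satisfy $f\succeq a$. For large $r$, all these $f$ have $f+r\rho\in M^+$, and so $L(f+r\rho)=X^{f+r\rho}$. The coefficient of $L(a+r\rho)$ in $FX^{r\rho}$ is therefore $v^{r\la(a,\rho)}F_a$. It lies in $v^{-Cr-C'}\Z[v]$ for all large $r$, which forces $\la(a,\rho)\ge-C$.

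Since $\la(f+\tB\gamma,\rho)=\la(f,\rho)-\langle\rho,\gamma\rangle$, only finitely many points of a bounded set satisfy this inequality. Hence $F_t$ is a Laurent polynomial, and $F\in\U$.
\end{proof}

By the Main Theorem, each cluster variable is pointed in each seed. Following \cite{Q17}, we call $t$ \emph{injective-reachable} if there is a seed $t_1$ whose exchangeable variables are pointed in $t$ at the vectors $-e_j$ $(j\in\Jex)$, up to order and modulo $\Z^{\Jfr}$. A sequence of mutations from $t$ to $t_1$ is a \emph{reddening sequence}.

A basis of $\U$ is a \emph{common triangular basis} if it is bar-invariant and satisfies (i), (iii) and (iv) of the Main Theorem. This is the notion of \cite{Q17}, with $v$ replaced by $v^{-1}$.

\begin{corollary}[cf.\ \cite{FL}]\label{cor:red}
If some seed is injective-reachable, then $\hU=\U$, and $\B$ is a common triangular basis of $\U$.
\end{corollary}

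\begin{proof}
Let $t$ and $t_1$ be as above. The cluster monomial $X_{t_1}^{r\rho}$ belongs to $\B$. In the seed $t$ it is pointed at $-rh$, for a fixed $h\in\rho+\Z^{\Jfr}$. So it equals $I_t^{rh}$, and Theorem \ref{th:mult}(iv) gives
\[
L_g\,X_{t_1}^{r\rho}\in v^{-r\la_t(g_t,h)}\LL .
\]
By Proposition \ref{prop:laurent}, applied in the seed $t_1$, we get $L_g\in\U$ and
\begin{equation}\label{eq:ineq}
\la_{t_1}(g_{t_1},\rho)+\la_t(g_t,h)\ge0 .
\end{equation}

Now let $F\in\hU$ and $c_g(F)\neq0$. By Proposition \ref{prop:exp}, we have $g_t=f+\tB_t\gamma$ and $g_{t_1}=f_1+\tB_{t_1}\gamma_1$. Here $\gamma,\gamma_1\in N^+$, and $f,f_1$ belong to finite sets depending only on $F$. Then \eqref{eq:ineq} reads
\[
\langle\rho,\gamma\rangle+\langle\rho,\gamma_1\rangle\le\la_t(f,h)+\la_{t_1}(f_1,\rho).
\]
This leaves only finitely many $g$. So $F$ is a finite linear combination of the $L_g$, which proves the corollary.
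\end{proof}

\begin{thebibliography}{GHKK}

\bibitem[AG]{AG} F. Ambrosino and D. Gaiotto, \emph{Renormalization group flow in Schur quantization}, JHEP 02 (2026), 057; arXiv:2503.16685.

\bibitem[BZ05]{BZ05} A. Berenstein and A. Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. 195 (2005), 405--455.

\bibitem[BZ14]{BZ14} A. Berenstein and A. Zelevinsky, \emph{Triangular bases in quantum cluster algebras}, Int. Math. Res. Not. (2014), 1651--1688.

\bibitem[CGS]{CGS} C. C\'ordova, D. Gaiotto and S.-H. Shao, \emph{Infrared computations of defect Schur indices}, JHEP 11 (2016), 106.

\bibitem[DM21]{DM21} B. Davison and T. Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. 226 (2021), 725--843.

\bibitem[FL]{FL} J. Fei and T. Liu, \emph{Common crystal lattices and upper global bases for quantum cluster algebras}, arXiv:2611.38705.

\bibitem[FZ02]{FZ02} S. Fomin and A. Zelevinsky, \emph{Cluster algebras I: Foundations}, J. Amer. Math. Soc. 15 (2002), 497--529.

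\bibitem[Ga]{Ga} D. Gaiotto, \emph{$K_{\mathfrak q}$-algebras}, arXiv:2609.38702.

\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018), 497--608.

\bibitem[KKKO]{KKKO} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. 31 (2018), 349--426; first part in arXiv:1412.8106.

\bibitem[KS14]{KS14} M. Kontsevich and Y. Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, in: Homological Mirror Symmetry and Tropical Geometry, Springer, 2014, 197--308.

\bibitem[L03]{L03} B. Leclerc, \emph{Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$}, Transform. Groups 8 (2003), 95--104.

\bibitem[MPS]{MPS} J. Manschot, B. Pioline and A. Sen, \emph{From black holes to quivers}, JHEP 11 (2012), 023.

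\bibitem[Mu16]{Mu16} G. Muller, \emph{The existence of a maximal green sequence is not invariant under quiver mutation}, Electron. J. Combin. 23 (2016), Paper 2.47.

\bibitem[Q17]{Q17} F. Qin, \emph{Triangular bases in quantum cluster algebras and monoidal categorification conjectures}, Duke Math. J. 166 (2017), 2337--2442.

\bibitem[Q20]{Q20} F. Qin, \emph{Dual canonical bases and quantum cluster algebras}, arXiv:2003.13674.

\bibitem[Q24]{Q24} F. Qin, \emph{Analogs of the dual canonical bases for cluster algebras from Lie theory}, arXiv:2407.02480.

\end{thebibliography}

\end{document}
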